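\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{dfnz}[teo]{Definition}
\newtheorem{conge}[teo]{Conjecture}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\HH{\mathcal H}
\def\K{\mathcal K}
\def\e{\varepsilon}

\begin{document}

\title[Nonconvex Hamilton--Jacobi Equations]{The Singular Set of Nonconvex
Hamilton--Jacobi Equations in Three Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a generic smooth Hamiltonian on a three--dimensional manifold, with no
convexity assumption, every Lipschitz viscosity solution has a continuous
gradient outside a rectifiable set of codimension one. The same holds for
evolution equations in two space dimensions.
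\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the singular set of a locally Lipschitz viscosity
solution of
\begin{equation}\label{HJ}
H(x,du(x),u(x))=0
\end{equation}
on a smooth three--dimensional manifold $M$, where $H:T^*M\times\R\to\R$ is
smooth but not convex in the momentum. This includes the equations
$u_t+h(t,x,D_xu)=0$ in two space dimensions.

\begin{dfnz}
A subset of $M$ is {\em rectifiable} if, up to a set of zero Hausdorff measure
$\HH^2$, it is contained in countably many Lipschitz graphs of dimension two
(equivalently, in countably many $C^1$ surfaces).
\end{dfnz}

The Clarke gradient $\partial u(x)$ is the convex hull of the limits of
$du(x_j)$ as $x_j\to x$. We set
$$
Sing=\{x\in M\,|\,\dim\partial u(x)\geq1\}\,.
$$
At every point outside $Sing$ the function $u$ is differentiable and its
differential is continuous.

When $H$ is uniformly convex in the momentum the solutions are semiconcave, and
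this makes $Sing$ rectifiable~\cite{CS,AAC}. Mantegazza and
Mennucci~\cite{MM} followed this route for the distance function on a Riemannian
manifold. They also proved that the closure of $Sing$ is rectifiable for regular
data, and ended by asking about the singular sets of more general, in particular
generic, Hamiltonians. The convex theory has since gone much further, see for
instance~\cite{LN,BDR} and the survey~\cite{CC}.

Without convexity there is no semiconcavity, and shocks can emit characteristics
as well as absorb them. In one space dimension the equation is equivalent to a
scalar conservation law, and structure theorems are due to Jensen and
Souganidis~\cite{JS} and to Bianchini and Marconi~\cite{BM}. For scalar
conservation laws in several variables there are the theorems of De Lellis, Otto
and Westdickenberg~\cite{DOW} and of Silvestre~\cite{S}. They rest on entropy
inequalities and do not apply to~\eqref{HJ}, where the gradient solves a system.
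For~\eqref{HJ} itself, much is known on the geometry of the singular surfaces of
solutions which are assumed to be piecewise smooth~\cite{Me,E}. We know of no
earlier rectifiability theorem for arbitrary solutions in more than two
variables.

\begin{teo}\label{generic}
There is a residual set of Hamiltonians $H\in C^\infty(T^*M)$, in the Whitney
topology, for which {\em every} locally Lipschitz viscosity solution of
$H(x,du)=0$, on any open subset of $M$, has a rectifiable singular set. The same
is true for $u_t+h(t,x,D_xu)=0$, $x\in\R^2$, for a residual set of smooth
functions $h$.
\end{teo}

The conditions behind this statement are explicit. Throughout, $T_p\Sigma$
denotes the {\em affine} tangent plane of a surface $\Sigma$ at $p$.

\begin{dfnz}
The zero set $\Sigma$ of $H_0\in C^\infty(\R^3)$ is {\em in general position} if
\begin{enumerate}
\item[(G1)] $dH_0\ne0$ on $\Sigma$;
\item[(G2)] no straight line has a contact of infinite order with $\Sigma$;
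\item[(G3)] the only singular points of the Gauss map of $\Sigma$ are Whitney
folds and cusps;
\item[(G4)] the tangent plane at a cusp is tangent at no other point, and no line
lies in the tangent planes at three distinct cusps.
\end{enumerate}
\end{dfnz}

The last two conditions are empty if the Gauss curvature of $\Sigma$ does not
vanish.

\begin{teo}\label{main}
Let $u$ be a locally Lipschitz viscosity solution of~\eqref{HJ} and let
$\mathcal G$ be the (Borel) set of points $x$ such that
$\{p\,|\,H(x,p,u(x))=0\}$ is in general position.
\begin{enumerate}
\item The set $J=\{x\in\mathcal G\,|\,\dim\partial u(x)=1\}$ is contained in
countably many Lipschitz graphs. If $x\in J$ and $\partial u(x)=[p,p']$ then, in
a chart, $u(x+z)-u(x)$ equals either $\max\{p\cdot z,p'\cdot z\}$ or
$\min\{p\cdot z,p'\cdot z\}$, up to $o(|z|)$.
\item The set $\{x\in\mathcal G\,|\,\dim\partial u(x)\geq2\}$ has zero $\HH^2$
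measure.
\end{enumerate}
In particular, $Sing\cap\mathcal G$ is rectifiable.
\end{teo}

No regularity of initial or boundary data is required, so this is a regularizing
effect of the nonlinearity. Some nonlinearity is necessary: the theorem applies to
$u_t+\cosh u_x-u_y^2=0$, but its conclusion is false for $u_t+u_x^2-u_y^2=0$
(Corollary~\ref{analytic}).

The proof follows the exposed points of $\partial u(x)$ through blow--ups.
Section~\ref{blow} shows that they travel backward along straight lines.
Section~\ref{pers} contains the substitute for semiconcavity: such a slope cannot
live only at microscopic scales. In Section~\ref{rect} we exclude large sets of
points with $\dim\partial u\ge2$, by induction on the number of directions along
which they are invariant. Theorem~\ref{generic} is deduced in
Section~\ref{special}. Three classical ideas are used: gradient bounds by doubling
of variables (see~\cite{B}), an iteration on levels in the manner of De Giorgi,
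and backward characteristics for extremal values, which also appear in~\cite{S}.

\section{Blow--ups of Viscosity Solutions}\label{blow}

We use the convention that $H\le0$ on the superdifferential $D^+u$ and $H\ge0$ on
the subdifferential $D^-u$. Both sets are contained in $\partial u$. For the
standard facts on viscosity solutions we refer to~\cite{BCD}.

Fix $H_0$ with $\Sigma=\{H_0=0\}$ in general position and write
$\nu(p)=DH_0(p)$.

\begin{dfnz}
Let $u_k$ be equi--Lipschitz viscosity solutions of $H_k(z,Du_k,u_k)=0$ on open
sets exhausting $\R^3$, where $H_k(z,p,r)\to H_0(p)$ in $C^\infty_{\rm loc}$.
Suppose that $u_k\to u$ locally uniformly and that the graphs of $\partial u_k$
converge, in the sense of Kuratowski, to a closed set. Let $\K(z)$ be the convex
hull of the fiber of this set over $z$. The pair $(u,\K)$ is called a
{\em state}. It has {\em values in} a compact convex set $K$ if $\K(z)\subset K$
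for every $z$.
\end{dfnz}

Then $u$ solves $H_0(Du)=0$, the map $\K$ is upper semicontinuous,
$\partial u\subset\K$, and the extreme points of $\K(z)$ lie on $\Sigma$. The pair
$(u,\partial u)$ is a state too. By a diagonal argument, the states with values
in $K$, taken modulo constants, form a compact family for the same convergence.
This family is invariant under translations and dilations.

A {\em blow--up} of a state at $z_0$ is a limit of the rescalings
$(u(z_j+r_jz)-u(z_j))/r_j$, with $z_j\to z_0$ and $r_j\to0$. It is a state with
values in $\K(z_0)$. In the same way, a blow--up at $x\in\mathcal G$ of the
solution in Theorem~\ref{main} is a state for $H_0=H(x,\cdot\,,u(x))$, with
values in $\partial u(x)$.

A vector $e$ {\em exposes} $p$ in $K$ if $p$ is the only maximum point of
$q\mapsto q\cdot e$ on $K$. We call $p$ a {\em corner} if it is exposed by an open
set of vectors. Since $K$ is the closed convex hull of its exposed points, an
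isolated exposed point is a corner. We write
$$
u_p(z)=u(z)-p\cdot z\,,\qquad Z_p=\{z\,|\,p\in\K(z)\}\,.
$$

\begin{prop}\label{rays}
Let a state have values in $K$, let $p$ be exposed in $K$ and let $z\in Z_p$. Then
the ray $z-t\nu(p)$, $t\ge0$, lies in $Z_p$ and $u_p$ is constant on it.
\end{prop}

\begin{proof}
We may suppose that $p=0$ and that $e$ exposes it. We must show that the closed
set $C=\{(z,u(z))\,|\,z\in Z_p\}$ is invariant under the flow of $(-\nu(p),0)$. By
the invariance theorem of Nagumo and Bony~\cite{Bo}, it suffices to prove that
$\nu(p)\cdot D_z\psi\le0$ at every strict local minimum point on $C$ of a smooth
function $\psi(z,r)$.

Suppose not. Adding a constant to $\psi$, we find a closed ball $B$ such that,
along the graph of $u$, we have $\nu(p)\cdot D_z\psi>0$ on $B$, $\psi<0$ at the
center and $\psi>0$ on $Z_p\cap\partial B$. Fix a small $\kappa>0$. For large $k$
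we have $\partial_eu_k<\kappa\psi(z,u_k)$ near $\partial B$, while the opposite
inequality holds at some point of $B$. Hence, if $A=A_k$ is large,
$$
u_k(z+\lambda e)-u_k(z)-\lambda\kappa\psi(z,u_k(z))-A\lambda^2
$$
has a positive maximum at an interior point $z$ of $B$ and some
$\lambda\in(0,1/k)$. Doubling the variables gives a limit $q_1$ of
superdifferentials at $z+\lambda e$ and a limit $q_2$ of subdifferentials at $z$,
with
$$
q_1-q_2=\lambda\kappa(D_z\psi+\psi_rq_2)\,,\qquad q_1\cdot e\ge\kappa\psi\,.
$$
By the second relation, $q_1$ and $q_2$ are as close to $0$ as we wish if $\kappa$
is small and $k$ is large. Subtracting the two viscosity inequalities we get
$c\lambda\kappa\le o(1)\lambda$ as $k\to\infty$, with $c>0$. This is absurd.
\end{proof}

We now describe $\Sigma$ near one of its points $p$. Let $e$ be a vector not
parallel to $\nu(p)$. We move $p$ to the origin and take linear coordinates
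$z=(t,y,s)$ with $\partial_t=\nu(p)$ and $\partial_s=e$. Covectors are written
$q=(\tau,\beta,\alpha)$. Near the origin $H_0$ has the sign of
$$
\tau+h(\alpha,\beta)\,,\qquad h(0)=0\,,\quad\nabla h(0)=0\,,
$$
and we also write $h(q)$ for $h(\alpha,\beta)$. We say that $e$ is {\em good} at
$p$ if $h_{\beta\beta}(0)\ne0$, that is, if the tangent direction annihilated by
$e$ is not asymptotic. By~(G3) there are no planar points, so the good vectors are
dense.

For a good $e$ consider the partial Legendre transform
$L(a,W)=\beta W-h(a,\beta)$, where $W=h_\beta(a,\beta)$. Then
$$
(h_\alpha,h_\beta)=(-L_a,W)\,,\qquad L_{aa}=-\det D^2h/h_{\beta\beta}\,.
$$
Condition~(G3) says that at the origin either $L_{aa}\ne0$, or $L_{aaa}\ne0$, or
$L_{aaaa}L_{aaW}\ne0$. In the last case $(L_{aa},L_{aaa})$ is a local
diffeomorphism. Using also~(G2), we find a small square $Q=[-r_0,r_0]^2$ of values
of $(\alpha,\beta)$ and constants $c,m>0$ such that, over $Q$,
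\begin{align}
&|L_{aa}|+|L_{aaa}|\ge c|a-a_*|\quad\text{for some number $a_*$}\,,\label{cusp}\\
&\max|\tau+h|\ge cr^m\quad\text{on every segment of length $r\le1$ in
$\R\times Q$}\,.\label{type}
\end{align}
Both estimates persist under $C^\infty$--small perturbations of $h$, with $a_*$
depending on the perturbation.

\begin{lemma}\label{isolated}
The points of $\Sigma$ with a given normal direction are isolated. If $l$ is a
line, the set $\{q\in\Sigma\,|\,l\subset T_q\Sigma\}$ has no accumulation point
outside $l$.
\end{lemma}

\begin{proof}
The function $L(a,0)$ vanishes to an order $k\in\{2,3,4\}$. Hence
$|\nabla h|\ge c(|W|+|a|^{k-1})$, which gives the first claim, and
$|h(q)|\le C|q|\,|\nabla h(q)|$. Now let $l\subset T_0\Sigma=\{\tau=0\}$ miss the
origin. If $l\subset T_q\Sigma$, then $h(q)+\nabla h(q)\cdot(q'-q)=0$ for all
$q'\in l$. As $l$ spans the plane, $|\nabla h(q)|\le C|h(q)|$ for small $q$, which
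forces $q=0$.
\end{proof}

\section{Persistence of Extremal Gradients}\label{pers}

In principle $\K$ could be much larger than $\partial u$, since the functions
$u_k$ could oscillate at small scales. The next result prevents this.

\begin{prop}\label{noloss}
Let a state have values in $K$ and let $p\in\Sigma$ be exposed in $K$ by a good
vector. Then $p\in\partial u(z)$ for every $z\in Z_p$. In particular, this holds
when $p$ is a corner.
\end{prop}

We use the coordinates above. Replacing $u(z)$ by $-u(-z)$ and reversing $t$, if
necessary, we assume $h_{\beta\beta}>0$. We take $Q$ so small that
$|\nabla h|<1$ on $Q$, and we extend $h$ outside $Q$ as a smooth function,
uniformly convex in $\beta$. A segment $[z,z+\ell e]$ is called {\em vertical},
and its {\em $b$--excess} is
$$
u(z+\ell e)-u(z)-b\ell\,.
$$

\begin{lemma}\label{double}
Given $\Lambda\ge1$, there is $N$ such that the following holds for all small
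$\Delta>0$, uniformly for small perturbations of $h$. Let $a_0\le0$ and let $u$ be
$\Lambda$--Lipschitz on the ball $B$ of radius $\Delta^{-N}$ around the origin.
Suppose that every $q\in\partial u$ with $\alpha\ge a_0-\Delta$ satisfies
$(\alpha,\beta)\in\frac12Q$ and
$$
\tau+h(q)\le\Delta^N\ \text{ if $q\in D^+u$}\,,\qquad
\tau+h(q)\ge-\Delta^N\ \text{ if $q\in D^-u$}\,.
$$
If a vertical segment of $B$ starting at the origin has $a_0$--excess at least
$1$, then some vertical segment of $B$ has $(a_0-\Delta)$--excess at least $2$.
\end{lemma}

The idea is the following. If the excess does not grow, the segments of almost
maximal excess move along straight characteristics. Changing $b$ slightly, each of
them emits a stream of such segments, which fills a large flat wall. The gradients
met in crossing this wall then describe a segment contained in $\Sigma$.

\begin{proof}
Suppose that all the $(a_0-\Delta)$--excesses in $B$ are less than $2$. We take
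$$
R=\Delta^{-n},\quad\delta=R^{-10},\quad T=R^{12},\quad
\rho=\delta\sqrt T=R^{-4},\quad N=100n,\quad\e=\Delta^N,
$$
with $n$ large. In this proof $O(X)$ means a quantity bounded by
$C\Delta^{-C}X$, and $X\gtrsim Y$ means $X\geq\Delta^CY/C$, where $C$ does not
depend on $n$. Thus $O(1/R)$ is small. We also fix $d=1/(100\Lambda)$ and
$c_0=d/10$. The times of the nodes defined below are multiples of $c_0$, and we
round time intervals accordingly.

For $b\in[a_0-3\Delta/4,a_0]$, a segment with nonnegative $b$--excess has length
at most $8/\Delta$. Define
$$
G_b(z)=\max_{0\le\ell\le9/\Delta}\big[u(z+\ell e)-u(z)-b\ell\big]\,,\qquad
V_b=u+G_b-bs\,.
$$
Then $0\le G_b<2$. The function $G_b$ is $2\Lambda$--Lipschitz in $z$, and it is
convex, nonincreasing and $(8/\Delta)$--Lipschitz in $b$.

Where $G_b>0$ the maximum is interior. There $V_b$ is locally independent of $s$
and is a viscosity subsolution of $V_t+h(b,V_y)\le\e$. Since $h(b,\cdot)$ is
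convex,
\begin{equation}\label{sub}
V_b(z)-V_b(z')\le\int_\gamma\big(L(b,\dot y)+\e\big)\,dt
\end{equation}
for every polygonal curve $\gamma\subset\{G_b>0\}$ from $z'$ to $z$, made of
vertical segments and of segments on which $t$ increases.

\smallskip
{\em Step 1. Chains.} Let $z=(t,y,s)$ satisfy $G_b(z)\ge1/2$ and let $I$ be the
component of $\{G_b(t,y,\cdot)>1/4\}$ containing $s$. On $I$ the function $u-bs$
oscillates by less than $2$, so $|I|\le16/\Delta$. For $(t',y')$ within distance
$d$ of $(t,y)$ we have $G_b\ge1/5$ on $\overline I$, and
$$
v(t',y')=\min_{s'\in\overline I}\big[u(t',y',s')-bs'\big]
$$
is attained in the interior of $I$. So $v$ is a supersolution of
$v_t+h(b,v_y)\ge-\e$, with $|v_y|\le r_0/2$. By comparison with the Hopf--Lax
formula, there is $W\in h_\beta(b,[-r_0/2,r_0/2])$ such that
$v(t,y)\ge v(t-c_0,y-c_0W)+c_0L(b,W)-c_0\e$.

Let $z'$ be a minimum point defining $v(t-c_0,y-c_0W)$. We join $z'$ to $z$ by a
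vertical segment followed by a segment with constant $s$. This curve lies in
$\{G_b\ge1/5\}$, and
\begin{equation}\label{super}
(u-bs)(z)-(u-bs)(z')\ge\int\big(L(b,\dot y)-\e\big)\,dt\,,\qquad
G_b(z')\ge G_b(z)-2c_0\e\,.
\end{equation}
The second inequality follows from the first and from~\eqref{sub}. Iterating, we
obtain a {\em $b$--chain} issued from $z$ and going backward in time. The points
$z,z',\dots$ are its {\em nodes}.

\smallskip
{\em Step 2. Choice of a level and of a time interval.} For $t\le0$ let $F(b,t)$
be the maximum of $G_b(t,\cdot)$ on the disc
$\Omega_t=\{|(y,s)|\le20(1-t)/(c_0\Delta)\}$. Chains do not leave these discs, so
$F(b,t)+2\e|t|$ does not decrease as $t$ runs backward through the multiples of
$c_0$. Moreover $F(b,0)\ge1$.

Consider $\delta^{-4}$ consecutive time intervals of length $4T$. On one of them,
say $[t_0-4T,t_0]$, the increment of this function has integral at most
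$3\delta^4$ with respect to $b$. As the increment is $O(1)$--Lipschitz in $b$,
$$
F(b,t)=F(b)+O(\delta^2)\quad\text{on this interval, where $F(b)=F(b,t_0)$}\,.
$$
The function $F$ is convex and $O(1)$--Lipschitz. Among $\gtrsim1/\delta$ disjoint
intervals of length $4\delta$ there is then one where $F'$ varies by $O(\delta)$.
So we can choose $a\in[a_0-\Delta/2,a_0-\Delta/4]$, with $|a-a_*|\ge\Delta/16$,
and $\ell_0$ such that
$$
F(b)=F(a)-\ell_0(b-a)+O(\delta^2)\qquad\text{for $|b-a|\le2\delta$}\,.
$$

Call a point $z$ over $\Omega_t$, with $t$ a node time in our interval,
{\em extremal} if $G_b(z)=F(b)+O(\delta^2)$ for some $b$ with $|b-a|\le\delta$.
By convexity in $b$ this then holds for all $|b-a|\le2\delta$, and the maximum
defining $G_a(z)$ is attained at $\ell=\ell_0+O(\delta)$. For $|b-a|\le\delta$,
the nodes of a $b$--chain issued from an extremal point are extremal. Only two
generations of chains will be used, so the implied constants stay under control.
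For extremal $z,z'$ and $|b-a|\le2\delta$, inequality~\eqref{sub} becomes
\begin{equation}\label{sub2}
u(z)-u(z')\le\int_\gamma L(b,\dot y)\,dt+b(s-s')+O(\delta^2)\,.
\end{equation}

\smallskip
{\em Step 3. Extremal chains are straight.} Take a $b$--chain of extremal nodes,
with $|b-a|\le\delta$ and with duration between $T$ and $3T$. Let $W$ be the mean
of $\dot y$. Let $q=(-h(b,\beta),\beta,b)$, where $h_\beta(b,\beta)=W$, and let
$\nu_q=(1,h_\beta(q),h_\alpha(q))$. We claim that any two nodes satisfy
\begin{equation}\label{straight}
z-z'=(t-t')\nu_q+O(\rho)\,,\qquad u(z)-u(z')=q\cdot(z-z')+O(\delta^2)\,.
\end{equation}

Let $\overline y$ be the affine function with the same end values as $y$, and set
$D=\int|\dot y-W|^2dt$ and $\omega=\max|y-\overline y|\le\sqrt{3TD}$. Replace $y$
by $y+\lambda(\overline y-y)$, with $\lambda=\min\{1,d/\omega\}$. The curve stays
in $\{G_b>0\}$ and, by uniform convexity, its action decreases by at least
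$c\lambda D$. Comparing~\eqref{super} and~\eqref{sub2} we get
$\lambda D=O(\delta^2)$. If $\lambda<1$ this gives $d<\omega=O(\delta^2T)$, which
is false. Hence $D=O(\delta^2)$.

This proves the claim for the $y$ component. It also proves it for $u$, because
$L(b,\dot y)=\beta\dot y-h(q)+O(|\dot y-W|^2)$. Finally, we use~\eqref{sub2} along
the chain at the levels $b'=b\pm\delta/\sqrt T$ and subtract~\eqref{super}:
$$
0\le(b'-b)\big[s-s'+L_a(b,W)(t-t')+O(\rho)\big]+O(\delta^2)\,.
$$
Since $L_a=-h_\alpha$, the claim for the $s$ component follows.

\smallskip
{\em Step 4. The main chain has a hyperbolic gradient.} Fix an $a$--chain of
duration $3T$ issued from a maximum point defining $F(a,t_0)$. We call it the
{\em main chain}, and from now on $q$ and $W$ refer to it.

It lies in $\{G_{a+\theta}>0\}$ for $|\theta|\le\Delta/100$. Applying~\eqref{sub}
at these levels, using~\eqref{straight} and dividing by $3T$, we get
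$$
L(a+\theta,W)-L(a,W)-\theta L_a(a,W)\ge-O(1/T)\,.
$$
By~\eqref{cusp}, $|L_{aa}|+|L_{aaa}|\ge c\Delta$ at $(a,W)$. Take
$|\theta|=c'\Delta$, with $c'$ small and $\theta L_{aaa}\le0$. Taylor's formula
gives $L_{aa}\ge|\theta L_{aaa}|/3-C\theta^2-O(1/T)$, and therefore
$L_{aa}\ge c''\Delta^2$. Thus
$$
-\det D^2h(q)\gtrsim1\,.
$$

Let $(1,\lambda_1)$ and $(1,\lambda_2)$ be the two null vectors of the quadratic
form $D^2h(q)$ in the $(\alpha,\beta)$--plane, and let
$$
m_i=(0,\ h_{\alpha\beta}+\lambda_ih_{\beta\beta},\
h_{\alpha\alpha}+\lambda_ih_{\alpha\beta})\,.
$$
The $y$ components of $m_1,m_2$ are $\pm\sqrt{-\det D^2h}$, and
\begin{equation}\label{msum}
m_1+m_2=\frac{2\det D^2h}{h_{\beta\beta}}\,e\,.
\end{equation}

\smallskip
{\em Step 5. Emitted chains follow asymptotic directions.} Let $z_1$ be a node of
the main chain at a time $t_1\in[t_0-2T,t_0-T]$. Consider an $(a+\theta)$--chain
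of duration $T$ issued from $z_1$, with $\theta=\pm\delta$. Let $q'$ be its
gradient, $z'$ its last node, and $\zeta$ the $(\alpha,\beta)$ part of $q'-q$.

Choose a multiple $\sigma$ of $c_0$, comparable to $1/|\zeta|\le1/\delta$, with
$\sigma|\nu_q-\nu_{q'}|\le d$. Let $z_\pm$ be the nodes of the main chain at the
times $t_1\pm\sigma$. The segments from $z'$ to $z_\pm$ stay within $4d$ of
extremal nodes, hence they lie in $\{G_{a+\theta}>0\}$. Their velocity is
$\nu_{q'}+O(1/T)$. So~\eqref{sub2} gives
$u(z_\pm)-u(z')\le q'\cdot(z_\pm-z')+O(1/T)$. Using~\eqref{straight} for both
chains we obtain $(q-q')\cdot(z_\pm-z_1)\le O(1/T)$, and then
$$
\big|h(q')-h(q)-\nabla h(q)\cdot\zeta\big|=|(q'-q)\cdot\nu_q|
=O\big(|\zeta|/T+|\zeta|^2\rho\big)\,.
$$
As $h_{\beta\beta}\ge c$, this first gives $|\zeta|\le C\delta$, and then
$D^2h(q)[\zeta,\zeta]=O(\delta^2R^{-2})$. Consequently, for $i=1$ or $i=2$,
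$$
\nu_{q'}-\nu_q=\theta\big(m_i+O(R^{-2})\big)\,.
$$
We call $i$ the {\em type} of the emitted chain. If $0\le\delta(t_1-t)\le2R$, its
node $z$ at time $t$ satisfies
\begin{equation}\label{emit}
z=z_1+(t-t_1)(\nu_q+\theta m_i)+O(1/R)\,,\qquad u_q(z)=u_q(z_1)+O(1/R)\,.
\end{equation}

\smallskip
{\em Step 6. All emitted chains have the same type.} Take a chain with
$\theta=\delta$ and one with $\theta=-\delta$, issued from the same node or from
adjacent nodes. Suppose that their types differ. By~\eqref{msum}
and~\eqref{emit}, after a time $R/\delta$ their nodes are within $O(1/R)$ of the
ends of a vertical segment of length $\gtrsim R$. The function $u_q$ takes almost
the same value at both ends. So this segment has $a$--excess $O(1/R)$ and
$(a_0-\Delta)$--excess $\gtrsim R$, against our assumption. Hence the two types
agree. Moving from node to node, all the emitted chains have one type, and we write
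$m_i=m$.

\smallskip
{\em Step 7. Conclusion.} Let $z_*$ be the node of the main chain at time
$t_0-3T/2$ and let
$$
\Pi=\{z_*+r\nu_q-r'm\ |\ |r|\le R,\ 0\le r'\le R\}\,.
$$
By~\eqref{emit} with $\theta=\delta$, every point of $\Pi$ is within distance $d$
of a node of an emitted chain. Therefore $u_q$ has oscillation $O(1)$ on $\Pi$,
and the segment $[z,z+\ell_0e]$ has $a$--excess at least $1/2$ for every
$z\in\Pi$. The parallelogram $\Pi$ makes an angle $\gtrsim1$ with $e$, and it
contains a disc of radius $\gtrsim R$ around its center $z_c$.

Let $b\in[a-\Delta/4,a]$. For a suitable $A=O(1)$, the function
$$
u(z+\ell e)-b\ell-q\cdot z-A|z-z_c|^2/R^2
$$
has an interior maximum on $\Pi\times[0,9/\Delta]$, and
$$
u(z+(\ell_0-\ell)e)+b\ell-q\cdot z+A|z-z_c|^2/R^2
$$
has an interior minimum there. We obtain $q^+\in D^+u$ and $q^-\in D^-u$, at two
points, with $q^\pm\cdot e=b$ and
$$
q^\pm=q+(b-a)w+O(1/R)\,,
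$$
where $w$ is the covector normal to $\Pi$ with $w\cdot e=1$. The two viscosity
inequalities give $|\tau+h|=O(1/R)$ at $q+(b-a)w$. As $b$ varies, this holds on a
segment of length at least $\Delta/4$. For large $n$ this
contradicts~\eqref{type}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{noloss}]
Let $z=0$ and let $\eta>0$ be small. Since $e$ exposes $p=0$, for large $k$ the
gradients of $u_k$ in the unit ball with $\alpha\ge-\eta$ are close to $p$.
Moreover, $u_k$ has a short vertical segment near the origin whose
$(-\eta/2)$--excess $F_0$ is positive. It may be arbitrarily small.

Set $F_j=2^jF_0$ and $\Delta_j=F_j^{1/(3N)}$. Suppose we have a segment with
$a_j$--excess at least $F_j$, where $a_j-\Delta_j\ge-\eta$. We claim that there is
a segment with $(a_j-\Delta_j)$--excess at least $F_{j+1}$. If the given segment
is longer than $F_j/\Delta_j$, we keep it. Otherwise we rescale by $F_j$ around
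its starting point and freeze the Hamiltonian there. The ball of
Lemma~\ref{double} corresponds to a ball of radius $\Delta_j^{2N}$, so the error
made by freezing is at most $C\Delta_j^{2N}\le\Delta_j^N$. The lemma gives the new
segment inside this ball.

We stop when $F_j$ exceeds a small number $F_*$. The sum of the $\Delta_j$ and the
sum of the radii are at most $CF_*^{1/(3N)}$, whatever $F_0$ is. So we can choose
$F_*>0$, independent of $k$, such that $u_k$ has a segment in $B_\eta(0)$ with
$(-\eta)$--excess at least $F_*$. The same is then true for $u$. As $\eta$ is
arbitrary, $p\in\partial u(0)$.
\end{proof}

\begin{prop}\label{diff}
If $(u,\K)$ is a state and $u$ is differentiable at $z$, then $\K(z)=\{Du(z)\}$.
\end{prop}

\begin{proof}
After a blow--up, $u=p_0\cdot z$ and the state has values in $K=\K(0)$. Suppose
$K\ne\{p_0\}$. By Proposition~\ref{noloss}, we get a contradiction if some
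$p\ne p_0$ is exposed by a good vector.

Almost every $e$ in the open set $\{\max_{q\in K}(q-p_0)\cdot e>0\}$ exposes a
point $p(e)\ne p_0$. By Proposition~\ref{rays} this point lies in
$$
\Gamma=\{q\in\Sigma\,|\,(q-p_0)\cdot\nu(q)=0\}\,,
$$
so $e$ is not parallel to $\nu(p(e))$. If the points $p(e)$ are countably many,
one of them is a corner and we are done.

Otherwise, we cover $\Gamma\setminus\{p_0\}$ by smooth curves whose tangent is
asymptotic only at isolated points. One is the parabolic curve, whose tangent is
asymptotic only at the cusps. Away from it and from $p_0$, the set $\Gamma$ is
itself a smooth curve, with tangent conjugate to $q-p_0$. This tangent is
asymptotic only if it is parallel to $q-p_0$. Such points cannot accumulate on the
curve, since $\Gamma$ would then have a contact of infinite order with a line
through $p_0$, against~(G2).

All but countably many points of a subset of a curve are accumulated by that
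subset from both sides. So some $p(e)$ is accumulated from both sides by points of
$K$, along a curve whose tangent at $p(e)$ is not asymptotic. The vector $e$
annihilates this tangent, hence it is good.
\end{proof}

\section{Rectifiability of the Singular Set}\label{rect}

We start with the points where the gradient has only two extreme values.

\begin{lemma}\label{segment}
If a state has values in a segment $[p,p']$, $p\neq p'$, then
$u_p(z)=f((p'-p)\cdot z)$, where $f$ is convex or concave and $0\le f'\le1$.
Moreover, $u_p$ is constant on $Z_p$.
\end{lemma}

\begin{proof}
The form of $u_p$ is clear. Suppose that $f$ is neither convex nor concave. Then
there are $s_1<s_2<s_3$ such that $f'(s_2)$ is strictly larger, or strictly
smaller, than both $f'(s_1)$ and $f'(s_3)$. A whole interval of slopes then occurs
both in sub-- and in superdifferentials of $f$. So $\Sigma$ contains a segment,
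against~(G2). Since $p$ is a corner, Proposition~\ref{noloss} shows that
$0\in\partial f$ on $Z_p$. The last claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, part 1]
Let $\partial u(x)=[p,p']$. By Proposition~\ref{noloss}, every blow--up centered
at $x$ has both $p$ and $p'$ in its Clarke gradient at the origin. By
Lemma~\ref{segment} it is $\max\{p\cdot z,p'\cdot z\}$ or
$\min\{p\cdot z,p'\cdot z\}$. In the first case $H_0\ge0$ on $[p,p']$ and in the
second $H_0\le0$. By~(G2) only one case occurs, which gives the expansion.

Suppose $x_j\to x$ and $\partial u(x_j)\to\partial u(x)$. We blow up at the scale
$|x_j-x|$ and apply Lemma~\ref{segment} to $p$ and to $p'$. This gives
$(p-p')\cdot(x_j-x)=o(|x_j-x|)$. Thus each $x\in J$ has a number $\e(x)>0$ such
that
$$
|(p-p')\cdot(x'-x)|\le\tfrac14|p-p'|\,|x'-x|
$$
whenever $x'\in J$ is $\e(x)$--close to $x$ and $\partial u(x')$ is
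$\e(x)$--close to $\partial u(x)$. Split $J$ into countably many sets on which
$\e(x)$ is bounded below and on which $x$, $\partial u(x)$ and the direction of
$p-p'$ vary little enough. Each of them lies in a Lipschitz graph.
\end{proof}

For a state, we call a point $z$ {\em simple} if $\dim\K(z)\le1$, and we denote by
$S$ the set of the other points.

\begin{lemma}\label{simple}
Let a state have values in $K$, let $p$ be exposed in $K$ and let $z\in Z_p$ be
simple.
\begin{enumerate}
\item $u_p(z')-u_p(z)=o(|z'-z|)$ as $z'\to z$ in $Z_p$.
\item Given $\delta>0$ and a neighborhood $D$ of $z$, there is $\e>0$ such that
all the points $z'\in B_\e(z)$ with $\K(z')\subset B_\e(p)$ lie in one component
of $D\cap\{\K\subset B_\delta(p)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both claims are clear if $\K(z)=\{p\}$, so let $\K(z)=[p,p']$. The first claim
follows from Lemma~\ref{segment} by blow--up.

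As in the previous proof, the blow--up centered at $z$ is unique. Say it is
$\max\{p\cdot z,p'\cdot z\}$, the other case being symmetric, and let $w=p-p'$. By
Proposition~\ref{diff}, $\K(z+rw)\to\{p\}$ as $r\downarrow0$. As $H_0\ge0$ on
$[p,p']$, every blow--up at $z$ is convex. If $z_j\to z$, $\K(z_j)\to\{p\}$ and
$r_j\downarrow0$, the corresponding blow--up has $p$ in its Clarke gradient at the
origin. So it is linear with gradient $p$ near $w$, and
$\K(z_j+r_jw)\to\{p\}$. Hence we can fix a small $r$ such that, for small $\e$,
the segments $[z',z'+rw]$ lie in $D\cap\{\K\subset B_\delta(p)\}$. Their ends lie
in a small ball around $z+rw$, which is contained in the same set.
\end{proof}

If $p$ is a corner, $u_p$ is nonincreasing along an open cone of directions. In
particular,
\begin{equation}\label{levels}
\text{the boundary of a level set of $u_p$ lies in two Lipschitz graphs.}
\end{equation}
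The next lemma shows that the gradient $p$ also spreads along these level sets,
across its own characteristics.

\begin{lemma}\label{paths}
Let a state have values in $K$, let $p$ be a corner of $K$ which is not a cusp of
$\Sigma$, and let $z\in Z_p$. There are $c,C>0$ such that for every $\e>0$ there
is a path, starting in $B_\e(z)$, along which
$$
|u_p-u_p(z)|<\e\,,\qquad\K\subset B_\e(p)\,,
$$
and whose projection along $\nu(p)$ has diameter between $c$ and $C$.
\end{lemma}

\begin{proof}
Let $z=0$, $p=0$, $u(0)=0$ and $\e<1$. We use the coordinates of
Section~\ref{blow}, with $e$ good and interior to the normal cone of $K$, so that
$|q|\le-C_0\alpha$ on $K$. We choose $\partial_y$ so that
$h_{\alpha\beta}(0)=0$, and we write $x=(y,s)$.

There is a matrix $B$ such that, for small spatial covectors $q$ with
$|q|\le-2C_0\alpha$,
\begin{equation}\label{virial}
q\cdot B\nabla h\le-c\varrho(q)\,,\qquad|q\cdot\nabla h-h|\le C\varrho(q)\,.
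\end{equation}
Indeed, if $D^2h(0)$ is invertible we take $B=-D^2h(0)^{-1}$ and $\varrho=|q|^2$.
At a fold, $h=k_1\beta^2+k_2\alpha^3$ plus terms of higher weight, with
$k_1k_2\ne0$. We then take $\varrho=\beta^2+|\alpha|^3$ and
$q\cdot B\nabla h=-k_1\beta h_\beta+k_2\alpha h_\alpha$.

Fix $\mu>0$ small, so that $X(x)=e+\mu Bx$ is close to $e$ for $|x|\le3$, and let
$\phi_\ell$ be its flow. Let $g(r)=(\e^2-r^2)/(2\e)$, so that $|g'|\le1$, and let
$\Theta:(-\e,\e)\to\R$ satisfy $\Theta'=1/g$. Set $v=\Theta(u)$ on
$\{|u|<\e\}$. For $0<\eta\ll\mu$ consider, where it is defined,
$$
\Phi(t,x,\ell)=v(t,\phi_\ell(x))-v(t,x)+\eta\ell\,,\qquad|x|<2\,,\quad
0<\ell<1/5\,.
$$
Since $u$ does not increase along $X$, we have $\Phi\le\eta\ell$. By
Proposition~\ref{noloss}, $\Phi$ takes a value $\Phi_0>0$ at some point as close
to the origin as we like. Let $\mathcal W$ be the component of $\{\Phi>0\}$
containing this point. We claim that $\mathcal W$ is not contained in
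$\{|x|<1,\ \ell<1/10\}$.

Otherwise, for small $\kappa,\kappa'>0$, the function
$\Phi-\kappa\sqrt{1+v(t,x)^2}-\kappa'\sqrt{1+t^2}$ has a maximum in $\mathcal W$,
at which $\ell\ge\ell_1=\Phi_0/(2\eta)$. Doubling the variables gives a limit
$(\tau_1,p_1)$ of superdifferentials of $v$ at $(t,\phi_\ell(x))$ and a limit
$(\tau_0,p_0)$ of subdifferentials at $(t,x)$, with
$$
|\tau_1-\lambda\tau_0|\le\kappa'\,,\qquad p_1\circ d\phi_\ell=\lambda p_0\,,\qquad
p_1\cdot X=-\eta\,,\qquad|\lambda-1|\le\kappa\,.
$$
Let $g_0,g_1$ be the values of $g(u)$ at the two points. The covectors
$g_i(\tau_i,p_i)$ belong to $K$, so they have size at most $C\eta$. The viscosity
inequalities give
\begin{equation}\label{diffh}
h(g_1p_1)/g_1-\lambda h(g_0p_0)/g_0\le\kappa'\,.
\end{equation}

Let $p(\sigma)$, $\sigma\in[0,\ell]$, solve $\dot p=-\mu B^Tp$, going from
$\lambda p_0$ to $p_1$. Let $\gamma(\sigma)$ interpolate geometrically between
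$g_0/\lambda$ and $g_1$. The two values of $v$ differ by at most $\eta\ell$ and
$|d\log g/dv|\le1$, so $|\dot\gamma/\gamma|\le2\eta$ if $\kappa\ll\eta\ell_1$.
With $q=\gamma p$, inequalities~\eqref{virial} yield
$$
\frac d{d\sigma}\frac{h(\gamma p)}\gamma
=\frac1\gamma\Big[-\mu\,q\cdot B\nabla h
+\frac{\dot\gamma}\gamma\,(q\cdot\nabla h-h)\Big]
\ge\frac{c\mu\varrho(q)}{2\gamma}\,.
$$
For fixed $\kappa$ the values of $v$ at the maximum are bounded. So the left side
of~\eqref{diffh} has a positive lower bound independent of $\kappa'$. This
contradiction proves the claim.

Take a path in $\mathcal W$ from the initial point to the first point with $|x|=1$
or $\ell=1/10$, and follow the midpoints $(t,\phi_{\ell/2}(x))$. In the second
case, add the final arc $(t,\phi_\sigma(x))$, $\ell/2\le\sigma\le3\ell/4$. The
resulting path has a projection of the required size, and $|u|<\e$ on it. Since
$u$ is monotone along an open cone and $\Phi>0$, the oscillation of $u$ on the
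ball of radius $c\ell$ around each point of the path is at most $\eta\ell$. By
compactness and Proposition~\ref{diff}, we have $\K\subset B_\e(p)$ at these
points if $\eta$ is small.
\end{proof}

We now prove that $S$ is negligible, first on surfaces, then on families of
parallel lines, and finally in general.

\begin{prop}\label{step2}
For every state, $S$ meets each Lipschitz graph in a set of zero $\HH^2$ measure.
\end{prop}

\begin{proof}
Suppose not. By Lusin's Theorem, $\K$ is continuous on a compact subset of
positive measure of the intersection. We blow up at a density point of this subset
where the graph has a tangent plane $\Pi$ and $u$ is tangentially differentiable.
We get a state with values in a set $K$, $\dim K\ge2$, such that
$$
\K=K\quad\text{and}\quad u=p_0\cdot z\qquad\text{on $\Pi$}\,.
$$
Let $l$ be the line of the covectors which agree with $p_0$ on $\Pi$.

The set $K$ has exposed points $p\notin l$. For any of them $\nu(p)\in\Pi$.
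Otherwise, by Propositions~\ref{rays} and~\ref{diff}, we would have $Du=p$ in a
half--space bounded by $\Pi$, and then $p\in l$. Proposition~\ref{rays} now gives
$(p-p_0)\cdot\nu(p)=0$, so $l\subset T_p\Sigma$. By Lemma~\ref{isolated}, all
these points are corners.

Suppose that they are all cusps. By~(G4) there are at most two, with distinct
tangent planes, so some $w\in\Pi$ satisfies $(p-p_0)\cdot w>0$ for each of them.
Then $u_{p_0}$ is nondecreasing along $w$. It is bounded on each line in this
direction, because it vanishes on $\Pi$. Translating to infinity along $w$ we get
a state with $\partial_wu_{p_0}=0$ and $\K(0)=K$, against
Proposition~\ref{noloss}.

So there is a corner $p\notin l$ which is not a cusp. Write $z=(t,x)$ with
$\partial_t=\nu(p)$. The translates of $u_p$ in $t$ form a precompact family. We
replace $u_p$ by an element of a minimal compact invariant set in its closure, and
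$\K$ by $\partial u$. The values of $u_p$ on $\Pi$ do not change, and
$\Pi\subset Z_p$ by Proposition~\ref{noloss}. Let
$A=\{x\,|\,\R\times\{x\}\subset Z_p\}$ and $f=u_p(0,\cdot)$. We claim that
\begin{equation}\label{recur}
x_j\to x\,,\quad\partial u(t_j,x_j)\to\{p\}\,,\quad u_p(t_j,x_j)\to r
\qquad\Longrightarrow\qquad x\in A\,,\quad f(x)=r\,.
\end{equation}
Indeed, let $\widetilde u$ correspond to a limit of the translates by $t_j$. By
Propositions~\ref{rays} and~\ref{noloss}, $p\in\partial\widetilde u(t,x)$ and
$\widetilde u_p(t,x)=r$ for all $t\le0$. By minimality, $u_p$ is a limit of
translates of $\widetilde u_p$ by times tending to $-\infty$. So~\eqref{recur}
follows, again from Proposition~\ref{noloss}.

As $p\notin l$, the function $u_p$ takes every real value $r$ on $\Pi$. Apply
Lemma~\ref{paths} at such a point and take a Hausdorff limit of the projected
paths as $\e\to0$. By~\eqref{recur}, the set $A\cap\{f=r\}$ contains a nontrivial
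continuum, so it has positive length for every $r$. On the other hand, $u_p=f$ on
$\R\times A$, and $Du_p=0$ almost everywhere on this set by
Proposition~\ref{diff}. So $\int_A|\nabla f|=0$, which contradicts the coarea
formula.
\end{proof}

The following remark will be used twice. Let a state have values in $K$ and let
$E=\{\K=K\}$. Given an exposed point $p$, we say that $z\in E$ is {\em $p$--flat}
if
$$
u_p(z')-u_p(z)=o(|z'-z|)\qquad\text{as $z'\to z$ in $E$}\,.
$$
By Proposition~\ref{rays} we can slide $z$ and $z'$ backward along $\nu(p)$
without changing this difference. Hence, by Lemma~\ref{simple},
\begin{equation}\label{flat}
\text{$z$ is $p$--flat if the ray $z-t\nu(p)$, $t\geq0$, contains a simple point.}
\end{equation}
If $z$ is flat for two distinct exposed points $p,p'$, then
$(p-p')\cdot(z'-z)=o(|z'-z|)$ in $E$. Such points lie in countably many Lipschitz
graphs. By Proposition~\ref{step2},
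\begin{equation}\label{twoflat}
\text{if $\dim K\ge2$, the points which are $p$--flat and $p'$--flat form an
$\HH^2$--null set.}
\end{equation}

\begin{prop}\label{step1}
For every state and every line $V$ through the origin, the set of points
$x\in V^\perp$ such that $S\cap(x+V)$ has positive length is $\HH^1$--null.
\end{prop}

\begin{proof}
Suppose not. This Borel set then contains a compact set of positive and finite
$\HH^1$ measure, which meets every disc of radius $r$ in measure at most $Cr$
(see~\cite{Ma}). Let $\mu$ be the product of this measure with the length on $V$.
By Lusin's Theorem, $\K$ is continuous on a compact subset of $S$ of positive
$\mu$ measure. We blow up at a $\mu$--density point of this subset, along radii
for which $\mu(B_r)\ge cr^2$.

We get a state with values in a set $K$, $\dim K\ge2$, and a nonzero
$V$--invariant measure, still called $\mu$, with $\mu(B_r)\le Cr^2$. Its support
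$V\times E'$ is contained in $E=\{\K=K\}$. Notice that $\HH^1(E')>0$.

Let $p$ be an exposed point with $\nu(p)\notin V$. By Proposition~\ref{step2},
almost every point of each half--plane $x+V-\R^+\nu(p)$ is simple. So, by
\eqref{flat}, $\mu$--almost every point is $p$--flat. By~\eqref{twoflat} there is
at most one such exposed point. If it exists, a further blow--up makes $u_p$
constant on the support of $\mu$.

For all the other exposed points, $\nu(p)\in V$ and $u_p$ is constant on the lines
$x+V$, $x\in E'$. Hence all the exposed points have the same component along $V$.
By Lemma~\ref{isolated} they are finitely many, so $K$ is a plane polygon and its
vertices are corners. By Proposition~\ref{diff}, $E$ does not meet the interior of
a level set of $u_p$. By~\eqref{levels} and Proposition~\ref{step2}, each such
level set then meets $E$ in an $\HH^2$--null set. In particular the exceptional
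vertex does not exist. So the plane of $K$ is tangent to $\Sigma$ at every vertex,
and by~(G4) no vertex is a cusp.

Choose three vertices $p_1,p_2,p_3$. The functions $f_i=u_{p_i}$ and the state
$(u,\partial u)$ are $V$--invariant, so we work with this state in the plane
$V^\perp$. By Proposition~\ref{noloss}, $\partial u=K$ on $E'$. Each level set of
$f_i$ meets $E'$ in an $\HH^1$--null set, so there is an uncountable set
$E''\subset E'$ on which all three $f_i$ are injective.

For $x\in E''$, let $\gamma_i^\e(x)$ be the projection of the path given by
Lemma~\ref{paths} for $p_i$. Let $\Gamma_i(x)$ be a Hausdorff limit of these
paths along a sequence $\e\to0$. It is a nontrivial continuum in
$Z_{p_i}\cap\{f_i=f_i(x)\}$. By separability there are distinct $x,x_j\in E''$
with $x_j\to x$ and $\Gamma_i(x_j)\to\Gamma_i(x)$ for $i=1,2,3$. The continuum
$\Gamma_i(x)$ has positive length. By~\eqref{levels} and
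Propositions~\ref{diff} and~\ref{step2}, it contains a simple point $y_i\ne x$.

Fix $\delta$ such that the open sets $U_i=\{\partial u\subset B_\delta(p_i)\}$ are
disjoint, and small discs $D_i$ around $y_i$, away from $x$. Take three points
$x_j$ of large index, and small disjoint closed discs $B_j$ around them which miss
the $D_i$. The values $f_i(x_j)$ are distinct. So, if the discs and then $\e$ are
small, the path $\gamma_i^\e(x_j)$ starts in $B_j$ and avoids the other two discs.
It lies in $U_i$ and passes close to $y_i$. By Lemma~\ref{simple}, the three paths
with the same index $i$ can be joined inside $D_i\cap U_i$.

We have found three disjoint connected sets, each of which joins the three discs
$B_j$ from outside. This gives a planar embedding of the complete bipartite graph
$K_{3,3}$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, part 2]
Suppose that the set has positive measure. Choose a compact subset of positive and
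finite $\HH^2$ measure, which meets every ball of radius $r$ in measure at most
$Cr^2$ and on which $\partial u$ is continuous. Blow up at a point of positive
upper density. We get a state with values in a set $K$, $\dim K\ge2$, such that
$E=\{\K=K\}$ carries a nonzero measure $\mu$ with $\mu(B_r)\le Cr^2$. Thus
$\HH^2(E)>0$.

Let $p$ be exposed in $K$. By Proposition~\ref{step1}, the points of $E$ whose
backward ray in the direction $\nu(p)$ lies in $S$ have an $\HH^1$--null
projection along $\nu(p)$. So they form an $\HH^2$--null set. By~\eqref{flat},
almost every point of $E$ is $p$--flat. Applying this to two distinct exposed
points, we contradict~\eqref{twoflat}.
\end{proof}

\section{Generic Hamiltonians and a Special Case}\label{special}

\begin{proof}[Proof of Theorem~\ref{generic}]
By Theorem~\ref{main}, it is enough to show that $M\setminus\mathcal G$ is
rectifiable for a generic $H$. If $x\notin\mathcal G$, the jets of $H(x,\cdot)$ at
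$k\le3$ distinct points of $T_x^*M$ satisfy one of the following semialgebraic
conditions. Each has codimension at least $3k+1$.
\begin{itemize}
\item Failure of~(G1): $H=0$ and $H_p=0$. Here $k=1$ and the codimension is $4$.
\item Failure of~(G2): the $5$--jet of $H$ vanishes along some direction. Here
$k=1$ and the codimension is $6-2=4$.
\item Failure of~(G3): $H=0$, and either the point is planar or
$L_{aa}=L_{aaa}=L_{aaaa}L_{aaW}=0$. Here $k=1$ and the codimension is $4$.
\item Failure of~(G4): either two zeros, one of them a cusp, have the same tangent
plane ($k=2$, codimension $2+2+3$), or three cusps have tangent planes through one
line ($k=3$, codimension at least $3+6+1$).
\end{itemize}
The $k$--tuples of points lying in a common fiber form a manifold of dimension
$3k+3$. By the multijet transversality theorem~\cite{GG}, for a residual set of
$H$ the bad $k$--tuples lie in countably many submanifolds of dimension at most
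two. Their projections on $M$ are rectifiable. For Hamiltonians of the form
$\tau+h(t,x,p)$, condition~(G1) is automatic and the same count applies to the
jets of $h$.
\end{proof}

For analytic Hamiltonians with nonvanishing curvature, of either sign, the answer
is complete.

\begin{cor}\label{analytic}
Let $H_0$ be real analytic on $\R^3$, with $dH_0\ne0$ on $\Sigma=\{H_0=0\}$, and
let the Gauss curvature of $\Sigma$ be nowhere zero. Then every Lipschitz
viscosity solution of $H_0(Du)=0$ has a rectifiable singular set if and only if
$\Sigma$ contains no segment.
\end{cor}

\begin{proof}
If there is no segment,~(G2) holds by analyticity and Theorem~\ref{main} applies.
Conversely, let $[p,p']\subset\Sigma$. Let $f'$ be the characteristic function of
a set which meets every interval in positive but not full measure. The function
$u=p\cdot z+f((p'-p)\cdot z)$ has $\partial u=[p,p']$ at every point. So it is a
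viscosity solution, with $Sing=\R^3$.
\end{proof}

In particular, the corollary applies to $u_t+h(D_xu)=0$ for every analytic $h$ on
$\R^2$ with $\det D^2h\ne0$.

\section{Some Open Problems}

Our results concern $Sing$ and not its closure. With merely Lipschitz data the
closure can be large even for the eikonal equation, as the example in~\cite{MM}
shows. We do not address the finer question raised there, whether the closure is
a finite complex for generic Hamiltonians and smooth data.

We also make no claim in more than three variables. The dimension enters in two
places: in Lemma~\ref{double} one generation of emitted chains fills a
hypersurface, and Proposition~\ref{step1} relies on the topology of the plane.

Finally, conditions~(G3) and~(G4) exclude some natural examples, such as
$u_t+(|D_xu|^2-1)^2=0$, where a plane is tangent to $\Sigma$ along a circle.
Corollary~\ref{analytic} suggests that they are not needed.

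\begin{conge}
Let $H_0$ be real analytic on $\R^3$, with $dH_0\ne0$ on its zero set. If this set
contains no segment, every Lipschitz viscosity solution of $H_0(Du)=0$ has a
rectifiable singular set.
\end{conge}

\begin{thebibliography}{99}

\bibitem{AAC} G.~Alberti, L.~Ambrosio and P.~Cannarsa, {\em On the singularities
of convex functions}, Manuscripta Math. {\bf 76} (1992), 421--435.

\bibitem{BCD} M.~Bardi and I.~Capuzzo-Dolcetta, {\em Optimal control and viscosity
solutions of Hamilton--Jacobi--Bellman equations}, Birkh\"auser, 1997.

\bibitem{B} G.~Barles, {\em A weak Bernstein method for fully nonlinear elliptic
equations}, Differential Integral Equations {\bf 4} (1991), 241--262.

\bibitem{BDR} S.~Bianchini, C.~De Lellis and R.~Robyr, {\em SBV regularity for
Hamilton--Jacobi equations in $\R^n$}, Arch. Ration. Mech. Anal. {\bf 200} (2011),
1003--1021.

\bibitem{BM} S.~Bianchini and E.~Marconi, {\em On the structure of
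$L^\infty$-entropy solutions to scalar conservation laws in one-space dimension},
Arch. Ration. Mech. Anal. {\bf 226} (2017), 441--493.

\bibitem{Bo} J.-M.~Bony, {\em Principe du maximum, in\'egalit\'e de Harnack et
unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques
d\'eg\'en\'er\'es}, Ann. Inst. Fourier {\bf 19} (1969), 277--304.

\bibitem{CC} P.~Cannarsa and W.~Cheng, {\em Singularities of solutions of
Hamilton--Jacobi equations}, arXiv:2101.02075.

\bibitem{CS} P.~Cannarsa and H.~M.~Soner, {\em On the singularities of the
viscosity solutions to Hamilton--Jacobi--Bellman equations}, Indiana Univ. Math.
J. {\bf 36} (1987), 501--524.

\bibitem{DOW} C.~De Lellis, F.~Otto and M.~Westdickenberg, {\em Structure of
entropy solutions for multi-dimensional scalar conservation laws}, Arch. Ration.
Mech. Anal. {\bf 170} (2003), 137--184.

\bibitem{E} L.~C.~Evans, {\em Envelopes and nonconvex Hamilton--Jacobi equations},
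Calc. Var. Partial Differential Equations {\bf 50} (2014), 257--282.

\bibitem{GG} M.~Golubitsky and V.~Guillemin, {\em Stable mappings and their
singularities}, Springer, 1973.

\bibitem{JS} R.~Jensen and P.~E.~Souganidis, {\em A regularity result for
viscosity solutions of Hamilton--Jacobi equations in one space dimension}, Trans.
Amer. Math. Soc. {\bf 301} (1987), 137--147.

\bibitem{LN} Y.~Y.~Li and L.~Nirenberg, {\em The distance function to the
boundary, Finsler geometry, and the singular set of viscosity solutions of some
Hamilton--Jacobi equations}, Comm. Pure Appl. Math. {\bf 58} (2005), 85--146.

\bibitem{MM} C.~Mantegazza and A.~C.~Mennucci, {\em Hamilton--Jacobi equations and
distance functions on Riemannian manifolds}, Appl. Math. Optim. {\bf 47} (2003),
1--25.

\bibitem{Ma} P.~Mattila, {\em Geometry of sets and measures in Euclidean spaces},
Cambridge University Press, 1995.

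\bibitem{Me} A.~A.~Melikyan, {\em Generalized characteristics of first order
PDEs}, Birkh\"auser, 1998.

\bibitem{S} L.~Silvestre, {\em Oscillation properties of scalar conservation
laws}, Comm. Pure Appl. Math. {\bf 72} (2019), 1321--1348.

\end{thebibliography}

\end{document}
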